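\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{conj}[teo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Res}{\operatorname{Res}}

\title[The index of the moduli part]{The index of the moduli part and sharp constants in effective b-semiampleness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f\colon(X,B)\to Z$ be an lc-trivial fibration whose general fibre has dimension $d$, index $r$ and effective boundary. We prove that there is an integer $m=m(d,r)$ such that $m$ times the moduli part $M_Z$ is the pullback of an ample Cartier divisor. Hence $kmM_Z$ is base-point-free for every large $k$. When the fibres are surfaces with standard coefficients, we find the optimal constant in the conjecture of Prokhorov and Shokurov: it is $6\,983\,776\,800$. For abelian fibres of any given dimension we determine all but finitely many of the admissible constants.
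\end{abstract}
\maketitle

\section{Introduction}

For an lc-trivial fibration $f\colon (X,B)\to Z$ with general fibre $(F,B_F)$, the canonical bundle formula reads
$$K_X+B+\frac1r(\varphi)=f^*(K_Z+B_Z+M_Z).$$
Here $r$ is the index of $(F,B_F)$, the discriminant $B_Z$ records the singular fibres, and the moduli part $M_Z$ records how the fibres vary. Throughout the paper $B_F$ is effective, and $Z$ is a smooth projective model on which the moduli part descends (see Section 2).

For elliptic fibrations, Kodaira's formula shows that $12M_Z$ is base-point-free, and no smaller multiple works in general. Prokhorov and Shokurov predicted a bound in every dimension.

\begin{conj}[{\cite[Conjecture 7.13.3]{PS}}]\label{ebs}
There is an integer $m$, depending only on $d=\dim F$ and $r$, such that $mM_Z$ is base-point-free.
\end{conj}

They proved the case $d=1$. Floris \cite{Flo} reduced the conjecture to the case $\dim Z=1$ and obtained an explicit constant when $M_Z\equiv0$. To state it, let $\phi$ be the Euler function and put
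$$\ell(b)=\operatorname{lcm}\{k\mid\phi(k)\le b\}.$$
If $(F,B_F)$ is klt and $b$ is the middle Betti number of a smooth model of its cyclic cover, then $M_Z\equiv 0$ implies $\ell(b)M_Z\sim0$ \cite[Theorem 1.3]{Flo}.

Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} have since proved that $M_Z$ is semiample, with no control on the multiple. The denominators of $M_Z$ are now bounded independently of $b$ \cite{OAI,HLS}. Hu, Liu and Shen \cite[Theorem 1.6]{HLS} also removed $b$ from Floris's theorem, still assuming $M_Z\equiv0$. Conjecture \ref{ebs} is known for abelian fibres and for primitive symplectic fibres with given $b_2$ \cite[Theorem C]{EFGMS}, following Fujino \cite{Fuj03}, and for $d=2$ \cite{ABB,EFGMS}. To our knowledge, the optimal constant was not known for any $(d,r)$ with $d\ge2$.

Our first result removes the hypothesis $M_Z\equiv0$ from the theorems of Floris and of Hu, Liu and Shen.

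\begin{teo}\label{main}
There is an integer $m=m(d,r)>0$ with the following property. Let $f\colon(X,B)\to Z$ be an lc-trivial fibration with fibres of dimension $d$ and index $r$, and let $\pi\colon Z\to Y$ be the contraction defined by $M_Z$. Then
$$mM_Z\sim\pi^*A$$
for an ample Cartier divisor $A$ on $Y$. If $(F,B_F)$ is klt, the conclusion also holds with $m=\ell(b)$.
\end{teo}

The numerically trivial case is the case where $Y$ is a point. The theorem does not follow formally from that case: a torsion line bundle on a fibre of $\pi$, for instance on a cycle of rational curves, can be trivial on every component and still have large order.

\begin{cor}\label{eventual}
With $m$ as in Theorem \ref{main}, the divisor $kmM_Z$ is base-point-free for every sufficiently large integer $k$. If $\kappa(M_Z)\le1$, this holds for every $k\ge\max\{1,2q(Z)\}$, where $q(Z)=h^1(Z,\OO_Z)$.
\end{cor}

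A bound for $k$ in terms of $d$ and $r$ would give Conjecture \ref{ebs}. We do not prove such a bound in general, so the full conjecture is not settled here. For the surfaces in the next theorem, however, we obtain the exact analogue of Kodaira's number $12=\ell(2)$.

\begin{teo}\label{surfaces}
Consider the lc-trivial fibrations with $d=2$ such that the coefficients of $B_F$ lie in $\{1-\frac1n\mid n\ge1\}\cup\{1\}$. For a positive integer $m$, the divisor $mM_Z$ is base-point-free for all of them if and only if $m$ is divisible by
$$\ell(20)=2^5\cdot3^3\cdot5^2\cdot7\cdot11\cdot13\cdot17\cdot19=6\,983\,776\,800.$$
The condition is already necessary for K3 fibrations. In particular, $\ell(20)$ is the optimal constant in Conjecture \ref{ebs} for $(d,r)=(2,1)$.
\end{teo}

For abelian fibres we find the optimal constant in Theorem \ref{main} and an explicit bound for $k$. Put $a(1)=12$ and $a(g)=\ell(2g)/2$ for $g\ge2$. Thus $a(2)=60$ and $a(3)=1260$.

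\begin{teo}\label{abelian}
Suppose that $F$ is an abelian variety of dimension $g$, and let $n=g(g+1)/2$. Then $k\,a(g)M_Z$ is base-point-free for every $k>\binom{n+1}2$. Conversely, if $mM_Z$ is base-point-free for all such fibrations, then $a(g)$ divides $m$.
\end{teo}

Section 2 lists the results that we quote. In Section 3 we attach a flat section to a trivialization of the Hodge bundle along a compact set, and we bound the rank of the relevant local system. Section 4 proves Theorem \ref{main}, and Section 5 proves Theorems \ref{surfaces} and \ref{abelian}.

The flat section shows that the Cartier index at a point of $Y$ divides the order of an eigenvalue of an integral matrix. We then bound this order with the Euler function, as in \cite{FM,Flo}. The study of the Hodge bundle along such fibres through limit mixed Hodge structures follows \cite{BFMT} and the work of Green, Griffiths and Robles discussed there; see also \cite{Flo23}. As in \cite{EFGMS}, we use that Baily--Borel compactifications are log canonical. The exact constant for K3 surfaces also requires a lower bound for the degrees of all subvarieties of these compactifications. We obtain it from the quasi-pullbacks of \cite{BKPS}.

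\section{Notations, definitions and known results}

The ground field is $\C$. For singularities of pairs we follow \cite{KM,Kol}.

\begin{defi}
An \emph{lc-trivial fibration} is a contraction $f\colon X\to Z$ of normal projective varieties, together with a $\Q$-divisor $B$, such that $K_X+B$ is $\Q$-linearly equivalent to a pullback from $Z$ and the general fibre $(F,B_F)$ is lc with $B_F\ge0$. Its \emph{index} is the least $r>0$ with $r(K_F+B_F)\sim0$.
\end{defi}

The definition in \cite{Flo} also allows certain non-effective $B_F$. We exclude these, as does Theorem \ref{bfmt} below.

Choose $\varphi\in\C(X)^*$ such that $K_X+B+\frac1r(\varphi)=f^*D$ for a $\Q$-divisor $D$. Put $B_Z=\sum(1-\gamma_P)P$, where $\gamma_P$ is the log canonical threshold of $f^*P$ over the generic point of the prime divisor $P$. Put $M_Z=D-K_Z-B_Z$. Our results hold for every choice of $\varphi$.

After a birational modification, $Z$ is smooth and the moduli part on every higher model is the pullback of $M_Z$ \cite{Amb,FG}. We always work on such a model. When we call a divisor base-point-free, we mean in particular that it is Cartier.

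\begin{teo}[{\cite[Theorem 1.5]{BFMT}}]\label{bfmt}
The divisor $M_Z$ is semiample.
\end{teo}

Let $\eta\neq0$ be a holomorphic top form on a smooth projective variety $U$. We write $T(U,\eta)$ for the smallest rational Hodge substructure of $H^{\dim U}(U,\Q)$ whose complexification contains $\eta$. Its dimension is unchanged by pullback along dominant generically finite rational maps \cite[Lemma 2.4]{HLS}.

\begin{teo}[{\cite[Theorem 1.1(i)]{HLS}}]\label{hls}
For every $n$ there is an integer $\beta_n$ with the following property. If $U$ is a resolution of a projective canonical $n$-fold with trivial canonical divisor, and $\eta$ is its top form, then $\dim T(U,\eta)\le\beta_n$.
\end{teo}

This recent result is used only to make the constant in Theorem \ref{main} independent of Betti numbers.

\begin{teo}[{\cite[Theorem 1.1]{Fuj10}}]\label{as}
Let $(Y,\Delta)$ be a projective lc pair of dimension $n$ with $\Delta\ge0$. Let $\mathcal L\equiv K_Y+\Delta+N$ be a line bundle, where $N$ is an ample $\Q$-divisor. If $N^j\cdot S>\binom{n+1}2^j$ for every subvariety $S$ of dimension $j\ge1$, then $\mathcal L$ is globally generated.
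\end{teo}

\begin{teo}[{\cite{Bor}; see also \cite{BKPS}}]\label{borcherds}
Let $II_{2,26}$ be the even unimodular lattice of signature $(2,26)$. There is a modular form $\Phi$ of weight $12$ and character $\det$ for $O^+(II_{2,26})$. Its divisor is the reduced union of the hyperplanes $\rho^\perp$, where $\rho\in II_{2,26}$ and $\rho^2=-2$.
\end{teo}

\section{Variation of Hodge structures and covering tricks}

\subsection{Variation of Hodge structures}

Let $Z$ be a connected complex manifold, $\Sigma$ a simple normal crossing divisor, and $Z_0=Z\setminus\Sigma$.

\begin{defi}
A \emph{Calabi--Yau variation} on $Z_0$ is a polarized integral variation of Hodge structure $\V$ of weight $w$, with an action of $\mu_r$ and a character $\chi$, such that the last nonzero step $\lambda=F^p$ of the Hodge filtration on the eigenspace $\V_\chi$ has rank one.

Trivialize $\V$ on the universal cover. We denote by $T$ the smallest rational subspace whose complexification contains all the lines $\lambda_x$, and we put $t(\V)=\dim T$.
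\end{defi}

The subspace $T$ is invariant under monodromy. There are only countably many rational subspaces, so for very general $x$ every rational subspace whose complexification contains $\lambda_x$ contains $T$. We write $H$ for the flat Hermitian form on $\V_\chi$ given by the polarization, normalized to be positive on $\lambda$.

Assume that the monodromies around $\Sigma$ are unipotent. Take coordinates centred at $z\in Z$ in which $\Sigma=\{\prod_{j\in I}t_j=0\}$. Let $V$ be the space of multivalued flat sections of $\V_\chi$ near $z$, let $N_j$ be the logarithms of the monodromies, and put $\tau_j=\frac1{2\pi i}\log t_j$. We use the following facts from \cite{Sch,CK82,CK89}.

\begin{enumerate}
\item[(H1)] The Hodge filtration is $\exp(\sum_I\tau_jN_j)F(t)$, with $F(t)$ holomorphic on the whole polydisc. Where $t_j=0$ we have $N_jF^a(t)\subseteq F^{a-1}(t)$. The local generators of the \emph{canonical extension} $\bar\lambda$ are the sections
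\begin{equation}\label{gen}
\sigma=\exp\Big(\sum_{j\in I}\tau_jN_j\Big)v(t),
\end{equation}
where $v(t)$ is a holomorphic generator of $F^p(t)$. Their Hodge norms are bounded above and below by powers of logarithms.

\item[(H2)] For $J\subseteq I$, all positive combinations of the $N_j$, $j\in J$, have the same weight filtration $W^J$, which we centre at $w$. The pair $(W^I,F(0))$ is the $\chi$-part of a mixed Hodge structure polarized by $N=\sum_IN_j$. In its Deligne splitting $V=\bigoplus V^{a,b}$, each $N_j$ has type $(-1,-1)$. For $a+b\ge w$, the map $N^{a+b-w}\colon V^{a,b}\to V^{w-b,w-a}$ is an isomorphism.

\item[(H3)] The filtration induced by $W^I$ on $\Gr^{W^J}_l$ is the weight filtration, centred at $l$, of any positive combination of the $N_j$ with $j\in I\setminus J$.

\item[(H4)] On the stratum where $t_j=0$ exactly for $j\in J$, the limit filtrations $\widetilde F(t)=\exp(\sum_{I\setminus J}\tau_jN_j)F(t)$ satisfy Griffiths transversality. They induce polarized variations on the primitive parts of $\Gr^{W^J}$, which do not depend on the coordinates.
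\end{enumerate}

Put $v=v(0)$. This vector spans $F^p(0)$, so it spans some $V^{p,q}$. Put $k=p+q-w$ and $N=\sum_IN_j$.

\begin{lem}\label{line}
We have $k\ge0$, and the following hold.
\begin{enumerate}
\item[(i)] $V^{a,b}=0$ for $b<w-p$, and $\Lambda_z:=\bigoplus_aV^{a,w-p}$ is the line spanned by $N^kv$.
\item[(ii)] Every $N_j$ kills $\Lambda_z$, and $H(v,N^kv)\ne0$.
\item[(iii)] $N^k$ kills $F^{p-1}(0)\cap W^I_{w+k-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $V^{a,b}\cong V^{w-b,w-a}$ for all $a,b$, and $V^{p,q}$ is the only nonzero piece with first index at least $p$. This gives $k\ge0$ and (i). It also gives the first part of (ii), because $N_j$ lowers the second index. In particular $v$ is primitive, so the polarization gives $H(v,N^kv)\ne0$.

The space in (iii) is the sum of the $V^{p-1,b}$ with $b\le q$. Its image under $N^k$ has second index at most $w-p$ and first index $p-1-k$. The line $\Lambda_z$ has first index $p-k$, so this image is zero by (i).
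\end{proof}

We call $\Lambda_z$ the \emph{limit line} at $z$. Given a local generator $\sigma$ of $\bar\lambda$, let $\xi_z(\sigma)$ be the element of $\Lambda_z$ with
$$H(v,\xi_z(\sigma))=1.$$
By (ii), it is a single-valued flat section on the part of $Z_0$ near $z$. A change of coordinates or of branches replaces $v$ by $\exp(\sum c_jN_j)v$. By (ii) again, this changes neither $\Lambda_z$ nor $\xi_z(\sigma)$. Moreover
\begin{equation}\label{scale}
\xi_z(\zeta\sigma)=\zeta\,\xi_z(\sigma)\qquad\text{if }|\zeta|=1.
\end{equation}

\begin{prop}\label{flat}
Let $\Xi\subseteq Z$ be a projective analytic subset, possibly reducible, and let $\sigma$ generate $\bar\lambda$ near $\Xi$. Then there are a neighbourhood $U$ of $\Xi$ and a flat section $\xi$ of $\V_\chi$ on $U\cap Z_0$ whose germ at every $z\in\Xi$ is $\xi_z(\sigma)$.
\end{prop}

\begin{proof}
Let $g\colon C\to\Xi$ be a morphism from a smooth connected projective curve. We first show that $\xi_{g(x)}(\sigma)$ is locally constant in $x\in C$.

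Let $J$ index the components of $\Sigma$ that contain $g(C)$. Let $C_0\subseteq C$ be the complement of the preimages of the other components. Write $N=\sum_JN_j$ and $W=W^J$. Fix $c\in C$, and use the notation above at $z=g(c)$.

\emph{Step 1: the weight of $v$ with respect to $W$ is constant.}
For small $t$ we can write $F(t)=\gamma(t)F(0)$, where $\gamma(t)-1$ strictly lowers the first index of the splitting at $z$. Suppose that $t_j=0$. Then $\gamma^{-1}N_j\gamma-N_j$ lowers the first index by at least two. By (H1) it also maps each $F^a(0)$ into $F^{a-1}(0)$. Hence it is zero. (This is the local normal form of \cite{CK89}.)

Along $C$, the operator $\gamma$ therefore commutes with $N$ and preserves $W$. Since $v(t)$ is proportional to $\gamma(t)v(0)$, the integer $k$ of Lemma \ref{line} is constant on $C_0$. For this $k$, at every point of $C$ we have
\begin{equation}\label{weight}
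v\in W_{w+k}\setminus W_{w+k-1},\qquad N^kv\ne0.
\end{equation}

\emph{Step 2: constancy on $C_0$.}
Put $\tilde v=\exp(\sum_{I\setminus J}\tau_jN_j)v$. By (H4), its class $[\tilde v]\in\Gr^W_{w+k}$ is a global generator of the last Hodge piece of a polarized variation on $C_0$. Let $h$ be the square of its Hodge norm.

Let $x$ be a coordinate on $C$ centred at $c$, and put $\tau=\frac1{2\pi i}\log x$. After rescaling the $t_j$, we can write
\begin{equation}\label{disc}
\tilde v=\exp(\tau N')v_1(x).
\end{equation}
Here $v_1$ is holomorphic, $v_1(0)=v(0)$, and $N'$ is a positive combination of the $N_j$ with $j\in I\setminus J$. By \eqref{weight}, $[\tilde v]$ generates the canonical extension at $c$. So $|\log h|=O(\log|\log|x||)$.

By Griffiths' curvature formula, $-\log h$ is subharmonic on $C_0$, and its Laplacian is the squared norm of the Higgs field on this Hodge piece, up to a positive factor. By the growth estimate, $-\log h$ extends to a subharmonic function on the compact curve $C$. Hence it is constant and the Higgs field kills $[\tilde v]$. It follows that $\nabla[\tilde v]=(\partial\log h)[\tilde v]=0$.

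The derivative of $\tilde v$ thus lies in $\widetilde F^{p-1}\cap W_{w+k-1}$. By Lemma \ref{line}(iii), applied at the points of $g(C_0)$, the vector $u=N^k\tilde v$ is locally constant. So is $H(\tilde v,u)$, which is a fixed multiple of $h$. Hence $\xi_{g(x)}(\sigma)$ is locally constant on $C_0$.

\emph{Step 3: the points outside $C_0$.}
Let $c\notin C_0$. In \eqref{disc} the vector $v_1$ is single-valued, while $u$ and $[\tilde v]$ are constant. Therefore
$$N'u=0,\qquad u=N^kv(0),\qquad N'[v(0)]=0\ \text{ in }\Gr^W_{w+k}.$$
By (H3), we get $v(0)\in W^I_{w+k}+W_{w+k-1}$. Both summands are bigraded for the splitting at $z$; the second is built from kernels and images of powers of $N$. The vector $v(0)$ spans one piece $V^{p,q}$ and does not lie in $W_{w+k-1}$. So it lies in $W^I_{w+k}$, which means $q-k\le w-p$.

The nonzero vector $u$ has second index $q-k$. Hence $u\in\Lambda_z$ by Lemma \ref{line}(i). Since $N'u=0$, we have $H(\tilde v,u)=H(v_1(x),u)$, and letting $x\to0$ shows that this constant is $H(v(0),u)$. Thus $\xi_{g(x)}(\sigma)=\xi_z(\sigma)$ for $x$ near $c$.

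\emph{Step 4: conclusion.}
Fix $z\in\Xi$ and a polydisc around it, and resolve the components of $\Xi$. At each point above $z$, choose algebraic local coordinates and a small ball that maps into the polydisc. The radial segments of these balls lie on algebraic curves. By properness, the images of the balls cover a neighbourhood of $z$ in $\Xi$.

By Steps 2 and 3, for $z'$ in this neighbourhood $\xi_{z'}(\sigma)$ is the germ of $\xi_z(\sigma)$ at $z'$. So the germs form a section of $j_*\V_\chi$ over $\Xi$, where $j\colon Z_0\to Z$ is the inclusion. A section of a sheaf over a compact subset of a manifold extends to a neighbourhood.
\end{proof}

\subsection{Covering tricks}\label{covering}

We now attach a Calabi--Yau variation to an lc-trivial fibration. We work over a sufficiently small dense open set $Z_0\subseteq Z$.

Take a dlt modification of $(X,B)$, followed by a log resolution $\widetilde X$ that is an isomorphism over the generic points of the lc centres. Let $\widetilde B$ be the crepant pullback of $B$. Let $S\subseteq\widetilde X$ be the strict transform of a minimal lc centre, or $S=\widetilde X$ in the klt case, and put $e=\dim S-\dim Z$. By adjunction \cite[Section 4.2]{Kol}, each component of a general fibre $S_z$ is crepant birational to a klt pair $(R,B_R)$ with $B_R\ge0$.

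The function $\varphi$ and the choices of $K_X$ and $K_Z$ give a relative $r$-canonical form $\theta$ with divisor $-r\widetilde B$. Let $U'\to\widetilde X\setminus\operatorname{Supp}\widetilde B$ be the $\mu_r$-cover of $r$-th roots of $\theta$. Let $\eta$ be the tautological root and $\chi$ its character.

The $\chi$-part of $F^dH^d(U'_z)$ is spanned by $\eta$. Indeed, it consists of the logarithmic forms $u\eta$ with $u\in\C(F)$. Such a function $u$ is regular in codimension one away from $B_F$. Along a component with coefficient $c>0$ it has order at least $c-1>-1$. So $u$ is regular on $F$, hence constant.

Let $S^\circ\subseteq S$ be the complement of the components of $\widetilde B$ that do not contain $S$. Let $S'\to S^\circ$ be the cover of $r$-th roots of $\Res\theta$. The iterated residue
$$\Res\colon H^d(U'_z,\Q)(d-e)\longrightarrow H^e(S'_z,\Q)$$
is a $\mu_r$-equivariant morphism of mixed Hodge structures. Put
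$$\V_z=\operatorname{im}(\Res)\cap W_eH^e(S'_z,\Q).$$
These spaces form a pure polarizable variation $\V$ of weight $e$ with an integral structure. Since the pairs $(R,B_R)$ are klt, the nonzero form $\Res\eta$ is holomorphic on a smooth compactification of $S'_z$. By strictness it spans the $\chi$-part of $F^e$. Thus $\V$ is a Calabi--Yau variation, and $\Res\eta$ generates $\lambda$.

A \emph{unipotent cover} is a morphism $\tau\colon Z'\to Z$ from a smooth projective variety with an action of a finite group $G$ over $Z$, such that:
\begin{itemize}
\item over $Z_0$, it is an \'etale Galois cover with group $G$;
\item the complement of $\tau^{-1}Z_0$ is a simple normal crossing divisor;
\item $\tau^*\V$ has unipotent monodromies around this divisor.
\end{itemize}
To construct one, trivialize the lattice modulo $3$ and resolve equivariantly.

\begin{prop}[\cite{Amb,FG}]\label{hodge}
On a unipotent cover, the divisor of the $G$-invariant rational section $\Res\eta$ of $\bar\lambda$ is $\tau^*M_Z$.
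\end{prop}

In the klt case this is \cite[Lemma 5.2 and Proposition 5.5]{Amb}. The general case reduces to it, because adjunction to a minimal lc centre preserves the moduli part \cite[proof of Theorem 1.1]{FG}. The extension $\bar\lambda$ is determined by the Hodge metric. So in the klt case it can be computed in the middle cohomology of any smooth projective model of the cyclic cover.

Let $\pi\colon Z'\to Y$ be a $G$-invariant morphism with $(\pi_*\OO_{Z'})^G=\OO_Y$. We say that $\bar\lambda^m$ \emph{descends near} $y\in Y$ if it has a $G$-invariant generator over an analytic neighbourhood of $y$. If this holds for all $y$, we say that $\bar\lambda^m$ \emph{descends}. Then $(\pi_*\bar\lambda^m)^G$ is an algebraic line bundle whose pullback is $\bar\lambda^m$.

\begin{lem}\label{dictionary}
Let $\tau\colon Z'\to Z$ be a unipotent cover.
\begin{enumerate}
\item[(i)] Let $Z\to Y$ be a contraction. Then $\bar\lambda^m$ descends to $Y$ if and only if $mM_Z$ is linearly equivalent to the pullback of a Cartier divisor on $Y$.
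\item[(ii)] If $\bar\lambda^m$ is generated by $G$-invariant global sections, then $mM_Z$ is base-point-free.
\end{enumerate}
\end{lem}

\begin{proof}
The invariant rational sections of $\bar\lambda^m$ are the sections $u(\Res\eta)^m$ with $u\in\C(Z)$. By Proposition \ref{hodge}, such a section has divisor $\tau^*((u)+mM_Z)$. It is therefore regular, or a generator, over an open subset of $Z$ exactly when $(u)+mM_Z$ is effective, or zero, on that subset. Both assertions follow.
\end{proof}

To bound $t(\V)$ we use a familiar device: twisting by a Fermat hypersurface replaces a pair by a variety with trivial canonical divisor.

\begin{lem}\label{rank}
The number $t(\V)$ is bounded in terms of $d$ and $r$. In the klt case, $t(\V)\le b$.
\end{lem}

\begin{proof}
Let $z$ be very general, and let $T_z\subseteq\V_z$ be the smallest rational Hodge substructure whose complexification contains $\lambda_z$. Then $t(\V)\le\dim T_z$. In the klt case, $T_z$ is a quotient of $T(E',\eta)$ for any smooth model $E'$ of the cyclic cover. This gives $t(\V)\le b$.

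In general, $T_z$ is stable under $\mu_r$. Consider the restriction of $T_z$ to the part of $S'_z$ above one component $R$ of $S_z$. Its kernel is a $\mu_r$-stable Hodge substructure that does not contain $\lambda_z$. Since the $\chi$-part of $F^e$ is a line, the orthogonal complement of the kernel contains $\lambda_z$. By minimality the kernel is zero.

There are at most $r$ components above $R$. It therefore suffices to bound $\dim T(R',\eta_R)$, where $R'$ is a smooth projective model of one of them and $\eta_R=\Res\eta$. After a small modification, we may assume that $lK_R$ is Cartier for some $l>0$.

Put $n=3r$. If $\omega$ is a local generator of the canonical sheaf of $R_{\rm reg}$, then $\eta_R^n=s^{-1}\omega^n$, where $s$ is a local equation of $nB_R$. Replacing $\omega$ by $u\omega$ multiplies $s$ by $u^n$. So the equations
$$s\,x_0^n+x_1^n+\dots+x_{n-1}^n=0$$
glue, by $x_0\mapsto u^{-1}x_0$, to an irreducible hypersurface $P^0$ in a $\PP^{n-1}$-bundle over $R_{\rm reg}$. Its singular locus lies in $\{s=x_1=\dots=x_{n-1}=0\}$, which has codimension at least two in $P^0$. Hence $P^0$ is normal.

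The map $(x_0^l:\dots:x_{n-2}^l)$ is finite from $P^0$ onto the restriction to $R_{\rm reg}$ of a $\PP^{n-2}$-bundle over $R$. Let $P$ be the normalization of this bundle in $\C(P^0)$. Then $P$ is projective, and $P\setminus P^0$ has codimension at least two.

Let $Q\subset\PP^{n-1}$ be the Fermat hypersurface of degree $n$, with coordinates $y_i$ and top form $\omega_Q$. The formulas $x_0=y_0\eta_R/\omega$ and $x_i=y_i$ for $i>0$ define a dominant generically finite map $R'\times Q\dashrightarrow P$. The product of $\omega$ with the residue form of the hypersurface generates the canonical sheaf of $P^0$ locally. It pulls back to $\eta_R\wedge\omega_Q$, so it does not depend on $\omega$. Hence $K_P\sim0$. This generator is square integrable, because its pullback is holomorphic. So it is holomorphic on a resolution, and $P$ is canonical.

By Theorem \ref{hls}, the class $\eta_R\otimes\omega_Q$ lies in a rational Hodge substructure of $H^e(R')\otimes H^{n-2}(Q)$ of dimension at most $\beta_{e+n-2}$. Contracting with $H^{n-2}(Q)^\vee$ gives
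$$\dim T(R',\eta_R)\le\beta_{e+n-2}\,b_{n-2}(Q).$$
Since $e\le d$ and $n=3r$, this proves the lemma.
\end{proof}

\section{Bounding the index of the moduli part}

Let $Z'$ be a smooth projective variety carrying a Calabi--Yau variation $\V$, with unipotent monodromies, on the complement $Z_0'$ of a simple normal crossing divisor. Let a finite group $G$ act on all these data. We allow elements of $G$ to act trivially on $Z'$. Let $\pi\colon Z'\to Y$ be a $G$-invariant morphism with $(\pi_*\OO_{Z'})^G=\OO_Y$.

By a \emph{monodromy transformation} we mean parallel transport from a point $x$ to $gx$, with $g\in G$, followed by $g^{-1}\colon\V_{gx}\to\V_x$. It preserves the lattice and the subspace $T$.

\begin{prop}\label{descent}
Suppose that some positive power of $\bar\lambda$ descends near $y\in Y$. Then there is a root of unity $\zeta$, of order $\nu$, such that:
\begin{enumerate}
\item[(i)] $\bar\lambda^\nu$ descends near $y$;
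\item[(ii)] a monodromy transformation acts by $\zeta$ on a limit line;
\item[(iii)] $\phi(\nu)\le t(\V)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s$ be an invariant generator of $\bar\lambda^k$ over a neighbourhood of $y$. Its $k$-th roots in $\bar\lambda$ form an \'etale $\mu_k$-cover $\widehat Z$, on which $G\times\mu_k$ acts. The pullback of $\bar\lambda$ to $\widehat Z$ has a tautological generator $\sigma$, and
$$(g,\zeta)^*\sigma=\zeta\sigma.$$
The group $G\times\mu_k$ permutes transitively the connected components of the fibre of $\widehat Z$ over $y$. Let $\Xi$ be one of them, and let $\widehat G$ be its stabilizer. Choose $\gamma=(g,\zeta)\in\widehat G$ such that $\zeta$ generates the image of $\widehat G$ in $\mu_k$.

(i) The section $\sigma^\nu$ is $\widehat G$-invariant. After shrinking the neighbourhood of $y$, the space $\widehat Z$ is the disjoint union of the translates of a $\widehat G$-stable neighbourhood of $\Xi$. Translating $\sigma^\nu$ from this neighbourhood gives a $(G\times\mu_k)$-invariant generator on $\widehat Z$. This is the pullback of a $G$-invariant generator of $\bar\lambda^\nu$.

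(ii) Apply Proposition \ref{flat} to $\Xi$ and $\sigma$. We obtain a flat section $\xi$ on $U\cap\widehat Z_0$, where $\widehat Z_0$ is the preimage of $Z_0'$ and $U$ is a connected neighbourhood of $\Xi$. The germs $\xi_z(\sigma)$ are canonical, so \eqref{scale} gives $\gamma^*\xi=\zeta\xi$ near $\Xi$.

Take $x\in\widehat Z_0$ close to a point $z\in\Xi$, and join $x$ to $\gamma x$ inside the connected set $U\cap\widehat Z_0$. The corresponding monodromy transformation multiplies $\xi(x)$ by $\zeta$, and $\xi(x)$ spans $\Lambda_z$.

(iii) The space $T_\C$ is stable under the $N_j$, and by \eqref{gen} it contains $v(0)$. So it contains $\Lambda_z$. Hence $\zeta$ is an eigenvalue of a rational automorphism of $T$, and its degree $\phi(\nu)$ is at most $\dim T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{bfmt}, some positive multiple of $M_Z$ is linearly equivalent to the pullback of an ample Cartier divisor on $Y$. Choose a unipotent cover. By Lemma \ref{dictionary}(i), a power of $\bar\lambda$ descends to $Y$.

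Let $t$ be either of the bounds for $t(\V)$ in Lemma \ref{rank}, and put $m=\ell(t)$. By Proposition \ref{descent}, $\bar\lambda^m$ descends near every point of $Y$. By Lemma \ref{dictionary}(i) again, $mM_Z\sim\pi^*A$ with $A$ Cartier. A multiple of $A$ is ample, so $A$ is ample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eventual}]
Every large multiple of an ample Cartier divisor is base-point-free. If $\kappa(M_Z)\le1$, then $Y$ is a point or a smooth curve of genus at most $q(Z)$. On a curve of genus $g$, every divisor of degree at least $2g$ is base-point-free.
\end{proof}

\section{The case of abelian varieties and surfaces}

\subsection{Baily--Borel compactifications}

We consider two kinds of arithmetic quotients $\Gamma\backslash D$, each of dimension $n$ and with a tautological Calabi--Yau variation.

\begin{enumerate}
\item[(S)] $L$ is a lattice of rank $2g$ with a nondegenerate alternating form, $D$ is the Siegel space and $\Gamma=Sp(L)$. The variation is $\bigwedge^gL$, so that $\lambda=\det F^1$. Here $n=g(g+1)/2$, and we put $c=g+1$.
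\item[(O)] $L$ is the orthogonal complement of a primitive vector of positive square in the K3 lattice, and $D$ is a component of its period domain. The group $\Gamma$ consists of the isometries that preserve $D$ and act trivially on $L^\vee/L$. The variation is $L$, so that $\lambda=F^2$. Here $n=19$, and we put $c=19$.
\end{enumerate}

Let $Y$ be the Baily--Borel compactification of $\Gamma\backslash D$. Choose a neat normal subgroup $\Gamma'\subseteq\Gamma$ of finite index, and put $G=\Gamma/\Gamma'$. Let $\widetilde Y$ be a smooth projective $G$-equivariant toroidal compactification of $\Gamma'\backslash D$, with simple normal crossing boundary $\Sigma$.

By \cite{BB} and \cite[Proposition 3.4]{Mum}, a power of $\bar\lambda$ descends to $Y$ and defines an ample $\Q$-line bundle $\lambda_Y$. Moreover $K_{\widetilde Y}+\Sigma\sim_\Q c\bar\lambda$. Push this forward to the Baily--Borel compactification of $\Gamma'\backslash D$ and take the quotient by $G$. By \cite[Proposition 5.20]{KM} we obtain an lc pair $(Y,\Delta)$ with $\Delta\ge0$ and
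\begin{equation}\label{lc}
K_Y+\Delta\sim_\Q c\lambda_Y.
\end{equation}
This observation is due to Alexeev \cite{Ale}.

\begin{lem}\label{transfer}
Suppose that the Hodge line of an lc-trivial fibration is that of a variation of type {\rm (S)} or {\rm (O)} with monodromy in $\Gamma$. If $\bar\lambda^m$ descends to a globally generated line bundle on $Y$, then $mM_Z$ is base-point-free.
\end{lem}

\begin{proof}
Take a unipotent cover $Z'$ corresponding to the kernel of $\pi_1(Z_0)\to G$. The period map is algebraic by Borel's theorem. After equivariant blow-ups, it extends to an equivariant morphism $Z'\to\widetilde Y$. Canonical extensions commute with this pullback. So $\bar\lambda^m$ is generated on $Z'$ by invariant sections, and Lemma \ref{dictionary}(ii) applies.
\end{proof}

The lower bounds come from isotrivial fibrations.

\begin{lem}\label{example}
Let $F$ be a smooth projective variety with $K_F\sim0$. Suppose that an automorphism of finite order multiplies its top form by a root of unity of order $\nu$. Then there is an lc-trivial fibration with fibre $F$ such that $mM_Z$ is base-point-free only if $\nu$ divides $m$.
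\end{lem}

\begin{proof}
Let the cyclic group $G$ generated by the automorphism act freely by translations on an elliptic curve $C$. Take $X=(F\times C)/G$, $B=0$ and $Z=C/G$. Then $\OO_Z(M_Z)=f_*\omega_{X/Z}$ is a torsion line bundle of order exactly $\nu$.
\end{proof}

\subsection{Fibrations in abelian varieties}

\begin{prop}\label{siegel}
In case {\rm (S)}, the bundle $\bar\lambda^{k\,a(g)}$ descends to a globally generated line bundle on $Y$ for every $k>\binom{n+1}2$.
\end{prop}

\begin{proof}
We first show that the roots of unity $\zeta$ in Proposition \ref{descent} satisfy $\zeta^{a(g)}=1$. A limit line is $\det E$, where $E=L^{1,0}\oplus L^{0,0}$ for a limit mixed Hodge structure on $L$. An element of $\Gamma$ that preserves this line preserves $E$. So it preserves $W_0=E\cap\bar E$ and $W_1=E+\bar E$.

This element has determinant $\pm1$ on $W_0$. On the polarized Hodge structure $\Gr^W_1$ it induces an automorphism $\alpha$, which has finite order. Thus
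$$\zeta=\pm\det(\alpha\mid H^{1,0}).$$
The orders of the eigenvalues of $\alpha$ divide $\ell(2g)$. This settles the case $g=1$.

Let $g\ge2$, and let $2^s$ be the largest power of $2$ dividing $\ell(2g)$, so that $s\ge3$. The $a(g)$-th power of an eigenvalue is $-1$ if its order is divisible by $2^s$, and is $1$ otherwise. The number of eigenvalues of the first kind is a multiple of $\phi(2^s)$, hence of $4$. Half of them occur on $H^{1,0}$. As $a(g)$ is even, we get $\zeta^{a(g)}=1$.

Hence $\bar\lambda^{a(g)}$ descends to an ample Cartier divisor $A$. By \eqref{lc},
$$kA\equiv K_Y+\Delta+\Big(k-\frac{g+1}{a(g)}\Big)A.$$
We have $a(g)\ge g(2g+1)>g+1$, so the coefficient of $A$ on the right exceeds $\binom{n+1}2$. Theorem \ref{as} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
The first assertion follows from Proposition \ref{siegel} and Lemma \ref{transfer}, applied to $R^1f_*\Z$.

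For the converse, let $q>2$ be a prime power with $\phi(q)\le2g$. Let $\Theta\subset(\Z/q)^*$ be a CM type. Multiplication by $\zeta_q$ on the abelian variety $\C^\Theta/\Z[\zeta_q]$ acts on the top form by $\zeta_q^{\sum\Theta}$. Replacing one $a\in\Theta$ by $-a$ changes the exponent by $2a$.

If $q$ is odd, one of these two exponents is prime to $q$, so we obtain the order $q$. If $q=2^s$, one of them is not divisible by $4$, so we obtain an order divisible by $2^{s-1}$. For $q=4$ the order is $4$. Take a product with another abelian variety to reach dimension $g$, and apply Lemma \ref{example}. This shows that every prime power dividing $a(g)$ divides $m$.
\end{proof}

\subsection{Fibrations in surfaces}

In case (O) the lattice has rank $21$. By Proposition \ref{descent}, near each point of $Y$ some power $\bar\lambda^\nu$ descends with $\phi(\nu)\le21$. Such an integer satisfies
\begin{equation}\label{sixtysix}
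\nu\le66\qquad\text{and}\qquad\nu\mid\ell(20).
\end{equation}
In particular $\ell(20)\lambda_Y$ is Cartier. This alone gives only that its degrees on subvarieties are at least $1$, which is not enough for Theorem \ref{as}. The next proposition gives a much better bound.

\begin{prop}\label{degree}
In case {\rm (O)}, every subvariety $S\subseteq Y$ of dimension $j$ satisfies
$$\lambda_Y^j\cdot S\ge(66\cdot1324)^{-j}.$$
\end{prop}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. Let $j\ge1$. If $S$ lies in the boundary, its normalization is the modular curve of a subgroup of finite index in $SL_2(\Z)$. There $\lambda_Y$ is the class of modular forms of weight one, which has degree at least $1/12$. So we may assume that $S$ meets $\Gamma\backslash D$.

Let $\widetilde S\subseteq D$ be an irreducible component of the preimage of $S$, and let $\Gamma_S$ be its stabilizer. The normalization of $S\cap(\Gamma\backslash D)$ is the quotient by $\Gamma_S$ of the normalization of $\widetilde S$.

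Write $L=2U\oplus2E_8(-1)\oplus\langle-2\delta\rangle$, where $U$ is the hyperbolic plane. A primitive vector of square $2\delta$ in $E_8$ embeds $L$ in $II_{2,26}=2U\oplus3E_8(-1)$. Extending by the identity on $L^\perp$ embeds $\Gamma$ in $O^+(II_{2,26})$.

Let $\mathcal R$ be the set of $\rho\in II_{2,26}$ with $\rho^2=-2$ that are orthogonal to every point of $\widetilde S$. These vectors are orthogonal to a positive plane, so they form an ADE root system of rank at most $26$. Its components have Coxeter number at most $50$, so $|\mathcal R|\le1300$. On the affine cone over the domain of $II_{2,26}$, put
$$\Psi(\omega)=\Phi(\omega)^2\Big/\prod_{\rho\in\mathcal R}(\rho,\omega).$$
By Theorem \ref{borcherds}, $\Psi$ is holomorphic and does not vanish identically on $\widetilde S$. The group $\Gamma_S$ permutes $\mathcal R$. So $\Psi$ is a $\Gamma_S$-invariant section of $\lambda^k$, where
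$$k=24+|\mathcal R|\le1324.$$

We check that $\Psi$ has no poles at the boundary. As a modular form, $\Phi$ has moderate growth: its Hodge norm at $x$ is $O(e^{C\operatorname{dist}(x,x_0)})$ for the invariant distance. The subdomain orthogonal to $\mathcal R$ is homogeneous under real isometries that fix every element of $\mathcal R$. Cauchy's inequalities at one point therefore give, at every point $x$ of this subdomain,
$$\|\Psi(x)\|\le C'\sup_{\operatorname{dist}(x,x')\le1}\|\Phi(x')\|^2.$$
Let $S'$ be a log resolution of the closure of the image of $\widetilde S$ in $\widetilde Y$. By the Schwarz lemma, on sectors of a punctured disc transverse to the boundary of $S'$, the distance to $x_0$ is $O(\log|\log|t||)$. So $\|\Psi\|$ has logarithmic growth. By (H1), $\Psi$ extends to a section of $\bar\lambda^k$ on $S'$.

Let $y\in S$, and let $s$ be an invariant generator of $\bar\lambda^\nu$ over a neighbourhood of $y$, with $\nu\le66$. The ratio $\Psi^\nu/s^k$ is a single-valued function on the normalization $S^{\rm n}$ of $S$, over this neighbourhood and away from the boundary. It is locally bounded, because it is holomorphic on $S'$. So it extends holomorphically across the boundary.

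The divisors $\frac1\nu\operatorname{div}(\Psi^\nu/s^k)$ glue to an effective $\Q$-divisor $E\sim_\Q k\lambda_Y$ on $S^{\rm n}$. Its nonzero coefficients are at least $1/66$, and $E\ne0$ because $\lambda_Y$ is ample. Let $S_1\subset S$ be the image of one of its components. Then
$$k\,\lambda_Y^j\cdot S=\lambda_Y^{j-1}\cdot E\ge\frac1{66}\,\lambda_Y^{j-1}\cdot S_1,$$
and the inductive hypothesis for $S_1$ gives the claim.
\end{proof}

\begin{cor}\label{k3}
In case {\rm (O)}, the bundle $\bar\lambda^{\ell(20)}$ descends to a globally generated line bundle on $Y$.
\end{cor}

\begin{proof}
It descends by \eqref{sixtysix}. We have
$$\ell(20)-19>16\,602\,960=\binom{20}2\cdot66\cdot1324.$$
By \eqref{lc} and Proposition \ref{degree}, Theorem \ref{as} applies with $N=(\ell(20)-19)\lambda_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
\emph{Sufficiency.} Replace $X$ by its normalization in $\C(X)(\sqrt[r]\varphi)$, and $B$ by its crepant pullback. The general fibre stays connected because $r$ is minimal. The log canonical thresholds, and hence $M_Z$, do not change \cite[Proposition 5.20]{KM}.

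Over a component of $B_F$ with coefficient $1-\frac1n$ the ramification index is $n$, so the new coefficient is $0$. Coefficients equal to $1$ remain equal to $1$. We may therefore assume that $r=1$ and that $B_F$ is reduced. Let $e$ be as in Section \ref{covering}.

If $e=2$, then $B_F=0$ and $F$ is canonical. Its minimal resolution is a K3 surface or an abelian surface. Resolve the generic fibre and choose a polarization. In the K3 case the primitive second cohomology is a variation of type (O), and we apply Corollary \ref{k3} and Lemma \ref{transfer}. In the abelian case we use Proposition \ref{siegel} instead, since $\ell(20)=60k$ with $k>6$.

If $e=1$, then $\V$ has weight one and $F^1$ has rank one. So it is of type (S) with $g=1$, and Proposition \ref{siegel} applies again.

If $e=0$, then $\V$ has rank one and monodromy in $\{\pm1\}$. So $\bar\lambda^2$ has an invariant flat generator, and $2M_Z\sim0$.

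\emph{Necessity.} By Lemma \ref{example}, it suffices to exhibit finite order automorphisms of K3 surfaces whose multipliers on the $2$-form have orders divisible by $32,27,25,7,11,13,17$ and $19$. Such examples are classical \cite{Kon,Ogu}, and we recall some.

Consider the elliptic surface $y^2=x^3+t^ax+t^b$. It has the automorphisms
$$(x,y,t)\mapsto(u^2x,u^3y,vt),\qquad v^a=u^4,\quad v^b=u^6.$$
They form a group of order $|6a-4b|$ and multiply $dx\wedge dt/y$ by $v/u$. This character is faithful when $\gcd(a-4,b-6)=1$. For the following exponents, the Weierstrass equation with coefficients of degrees $(8,12)$ is minimal everywhere, so the surface is a K3 surface.
$$
\begin{array}{c|cccccc}
(a,b)&(2,11)&(5,4)&(5,2)&(5,1)&(7,2)&(7,1)\\\hline
\text{order}&32&14&22&26&34&38
\end{array}
$$
On the K3 surface $y^2=x^3+t+t^{10}$, take $u$ of order $54$ and $v=u^6$. The multiplier $u^5$ has order $54$.

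Finally, the double plane $w^2=x_0^6+x_0x_1^5+x_1x_2^5$ is branched along a smooth sextic. For $\zeta$ of order $25$, the automorphism $(x_1,x_2)\mapsto(\zeta^{-5}x_1,\zeta x_2)$ has multiplier $\zeta^{-4}$, which has order $25$.
\end{proof}

\end{document}
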